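\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[round]{natbib}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tC}{\widetilde{\mathcal{C}}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wg}{\mathrm{Wg}}
\newcommand{\mass}{\mathrm{mass}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{Spectral Edges of Haar Unitaries in Higher Tensor Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} A tensor product expander is a small set of unitary matrices whose Kronecker powers have a spectral gap. For $g$ independent Haar elements of $\mathrm U(N)$, the norm of the associated adjacency operator is known to approach the Ramanujan value $2\sqrt{2g-1}$ in every nontrivial irreducible tensor representation. The size of the error in the higher representations has remained open. There the number of random parameters is much smaller than the dimension. We prove that the error is at most $N^{-2+\eps}$, simultaneously in all irreducible representations of degree between $3$ and $N^\delta$. This is far below the scale $N^{-2/3}$ of edge fluctuations for $N\times N$ matrices. We then determine the limiting distribution of the gap of a random tensor product expander of every order $2\le t\le N^{\delta}$. On the scale $N^{-4/3}$, the excess over the Ramanujan value converges to the maximum of zero and two independent Tracy--Widom variables.

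\bigskip
\noindent{\bf Keywords:} Kronecker product; Strong convergence; Tensor product expander; Tracy--Widom law; Weingarten calculus

\section{Introduction}

Sums of Kronecker products of unitary matrices arise in quantum information, in operator algebras, and in the study of random walks on compact groups. Given $U_1,\ldots,U_g\in\mathrm U(N)$, consider
\begin{equation}\label{eq:tpe}
\sum_{s=1}^g\Big[U_s^{\otimes t}\otimes\overline U_s^{\otimes t}+\big(U_s^{\otimes t}\otimes\overline U_s^{\otimes t}\big)^*\Big],
\end{equation}
and let $\Lambda_t$ be its norm on the orthogonal complement of the $\mathrm U(N)$-invariant vectors. The ratio $\Lambda_t/2g$ is the rate at which the $t$-th moments of the random walk generated by the $U_s^{\pm1}$ approach those of the Haar measure. A family for which this ratio is bounded away from one is a $t$-tensor product expander \citep{HH}, or a quantum expander when $t=1$. The benchmark for $\Lambda_t$ is the Ramanujan value $2\sqrt{2g-1}$, the norm of the adjacency operator of the free group.

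For independent Haar matrices, \citet{Has} showed that $\Lambda_1$ converges to this value as $N\to\infty$, and \citet{HH} extended his analysis to higher $t$. These statements are instances of strong convergence, which \citet{CM14} established in the defining representation and \citet{BC} in tensor representations. \citet{MdlS} allowed the degree of the representation to grow like $N^{1/42-\eps}$, and \citet{CGH} raised the exponent to nearly $1/3$. The last paper also gives an error of order $N^{-1/2}$, up to logarithms, for general polynomials in the defining representation.

Much more is known for random regular graphs. \citet{HMY} proved that their extreme nontrivial eigenvalues have Tracy--Widom fluctuations around the Ramanujan value. The corresponding question for \eqref{eq:tpe} is to find the order and the limiting law of $\Lambda_t-2\sqrt{2g-1}$. Its main difficulty lies in the higher irreducible constituents. A constituent of degree $k$ has dimension of order $N^k$, while the model has only $gN^2$ parameters. To our knowledge, no error bound below $N^{-2/3}$ has been published in any degree $k\ge3$.

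In this paper we prove the two-sided bound $N^{-2+\eps}$ in all degrees $3\le k\le N^\delta$ at once, and use it to answer the question for every $2\le t\le N^{\delta}$. The higher constituents pin an eigenvalue to the Ramanujan value, and only the adjoint representation can move visibly beyond it. The limiting law therefore has an atom at zero, of mass about $0.69$, and it does not depend on $t$. The edge fluctuations of the adjoint representation are needed as an ingredient, and we include their derivation to keep the paper self-contained.

Several of our tools come from earlier work. Moments of non-backtracking words and their reduction to diagrams follow \citet{FS}, and the passage from high moments to edge statistics follows \citet{Sos}. The description of Haar integrals by surfaces is that of \citet{MP}. Inserting the projection onto traceless tensors, so as to forbid trivial matchings, is an idea of \citet{Mag} that is also used by \citet{MdlS}. The new step is to sum over the words and the surfaces together. We show that the $k$ sheets of a surface run in parallel except on short pieces, and that the number of long parallel pieces is at most $3/\min(k,3)$ times minus the Euler characteristic. For $k\geq3$ this permits words of length $N^{1-\eps}$, which is essentially the limit of the moment method.

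Section~\ref{sec:model} describes the model. Section~\ref{sec:exp} sets up the expansion and states three lemmas on it. The moment and norm bounds are in Section~\ref{sec:asymp}, and the limiting law is in Section~\ref{sec:gap}. Proofs are given in two appendices.

\subsection{Notations}

The integer $g\ge2$ is fixed, and
\[
q=2g-1,\qquad A=\frac{q(q+1)}{(q-1)^2}.
\]
The trace $\Tr$ is not normalized, and $\|\cdot\|$ is the operator norm. For a permutation $\alpha$, $|\alpha|$ is the least number of transpositions with product $\alpha$. For an integer $h\ge0$ we put $\bar h=\max(h,1)$. The Chebyshev polynomials are defined by $T_j(\cos x)=\cos jx$, and $\beta_m(j)$ is the probability that a simple random walk on $\mathbb Z$ is at $j$ after $m$ steps. We use the standard bound $\beta_m(j)\le Cm^{-1/2}e^{-cj^2/m}$. The GOE Tracy--Widom distribution function \citep{TW} is $F_1$.

Constants $C,c>0$ may change from line to line. They may depend on $g$, on $\eps$, and on the number $p$ of traces under consideration. They never depend on $N$ or on the representation, and $N$ is always assumed large in terms of $g,\eps,p$.

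\section{Haar Unitaries in Tensor Representations}\label{sec:model}

Let $U_1,\ldots,U_g$ be independent Haar elements of $\mathrm U(N)$. For a unitary representation $\pi$, set
\[
H_\pi=\sum_{s=1}^g\big[\pi(U_s)+\pi(U_s)^*\big],\qquad Y_\pi=\frac{H_\pi}{2\sqrt q}.
\]
For partitions $\lambda\vdash a$ and $\mu\vdash b$ with $a+b\le N$, let $\pi_{\lambda,\mu}$ be the irreducible representation with highest weight $(\lambda_1,\lambda_2,\ldots,0,\ldots,-\mu_2,-\mu_1)$. We call $k=a+b$ its {\it degree}, and write
\[
\kappa=\min(k,3),\qquad n=\dim\pi_{\lambda,\mu}.
\]
From now on $\pi=\pi_{\lambda,\mu}$ with $k\ge1$, and $\chi_\pi$ is its character. There are at most $4^k$ such representations of degree $k$. Every vector with $a$ entries equal to $1$, $b$ entries equal to $-1$, and the others zero, is a weight. Hence $(N/k)^k\le n\le N^k$. The adjoint representation is the case $a=b=1$.

We use two facts from \citet{Koi}. Let $V=\mathbb C^N$, let $\rho$ be the action of $\mathrm U(N)$ on $V^{\otimes a}\otimes\overline V^{\otimes b}$, and let $P$ be the orthogonal projection onto the common kernel of the $ab$ contractions. First, the range of $P$ decomposes under $\mathrm U(N)\times S_a\times S_b$ as $\bigoplus_{\lambda,\mu}\pi_{\lambda,\mu}\otimes[\lambda]\otimes[\mu]$. Therefore
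\begin{equation}\label{eq:char}
\chi_\pi(U)=\frac1{a!\,b!}\sum_{\alpha\in S_a\times S_b}\chi_{[\lambda]\otimes[\mu]}(\alpha)\,\Tr\big(\alpha P\rho(U)\big).
\end{equation}
Second, if $N\ge2t$, the irreducible constituents of $V^{\otimes t}\otimes\overline V^{\otimes t}$ are exactly the $\pi_{\lambda,\mu}$ with $|\lambda|=|\mu|\le t$. Thus
\begin{equation}\label{eq:Lambda}
\Lambda_t=\max_{1\le|\lambda|=|\mu|\le t}\|H_{\pi_{\lambda,\mu}}\|.
\end{equation}

\section{Expansion of the Traces}\label{sec:exp}

\subsection{Reduced words}

We identify a word in the free group on $g$ generators with its value at $(U_1,\ldots,U_g)$. For $\ell\ge1$ define
\[
Z_\ell=q^{-\ell/2}\sum_w\chi_\pi(w),
\]
where $w$ runs over the cyclically reduced words of length $\ell$. The sum is $\Tr B^\ell$, where $B$ is the block matrix $(\mathbf 1\{y\ne x^{-1}\}\pi(y))_{x,y}$ indexed by the $2g$ letters. The Ihara--Bass formula \citep{Bass},
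$\det(I-zB)=(1-z^2)^{(g-1)n}\det(I-zH_\pi+qz^2I)$, gives
\begin{equation}\label{eq:ihara}
2\Tr T_\ell(Y_\pi)=Z_\ell-n(q-1)q^{-\ell/2}\,\mathbf 1\{\ell\text{ even}\}.
\end{equation}
In particular $Z_\ell$ is real. We also need the truncation $f_{m,\ell}=\sum_{|j|\le\ell}\beta_m(j)T_{|j|}$ of the identity $x^m=\sum_j\beta_m(j)T_{|j|}(x)$. By \eqref{eq:ihara},
\begin{equation}\label{eq:f}
\Tr f_{m,\ell}(Y_\pi)=n\nu_{m,\ell}+\sum_{j=1}^\ell\beta_m(j)Z_j,\qquad
\nu_{m,\ell}=\beta_m(0)-\sum_{1\le i\le\ell/2}(q-1)q^{-i}\beta_m(2i).
\end{equation}

\subsection{Gluings}

Fix $a,b$ and $p\ge1$. For positive integers $\bl=(\ell_1,\ldots,\ell_p)$ with sum $|\bl|$, let $\cC$ be a disjoint union of $p$ oriented cycles. The $i$-th cycle consists of $\ell_i$ {\it slots}, one for each letter of a word. The points between slots are {\it gaps}, and one gap of each cycle is its {\it root}. Every slot is divided at its midpoint into two {\it sides}.

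Let $R$ be the bouquet of $g$ loops, with each loop also divided into two edges. A tuple $\bw=(w_1,\ldots,w_p)$ of words of lengths $\bl$ defines a map $\cC\to R$. This map is locally injective exactly when the words are cyclically reduced. Only such tuples are considered below.

Choose $\alpha_1,\ldots,\alpha_p\in S_a\times S_b$, and let $\tC\to\cC$ be the $k$-fold cover with these monodromies. The $kp$ lifts of the roots carry distinct labels and are called {\it marks}. Orient the first $a$ sheets along $\cC$ and the last $b$ sheets against it. Now pair the sides of $\tC$, and identify each pair so as to reverse the orientation. The result is an oriented ribbon graph $G$ with boundary $\tC$. The vertices of $\tC$ are its corners. A tuple $\bw$ is {\it compatible} with the pairing if the map $\tC\to\cC\to R$ factors through $G$.

A {\it gluing} $\gamma$ is a choice of $\bl$, of the $\alpha_i$, and of a pairing, such that
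\begin{enumerate}
\item[(G1)] two paired sides never lie over the same side of $\cC$;
\item[(G2)] at least one tuple $\bw$ is compatible with it.
\end{enumerate}
By (G2), $G$ has no vertex of degree one. Its vertices of degree at least three are {\it branch vertices}. The {\it excess} of $\gamma$ is
\[
h=-\chi(G)=\sum_{v\in G}\Big(\frac{\deg v}2-1\Big).
\]
There are at most $2h$ branch vertices, their degrees add up to at most $6h$, and $h\le k|\bl|$. A vertex of $G$ is {\it simple} if its corners lie over distinct points of $\cC$.

\begin{lemma}\label{lem:exp}
Let $0<\eps<1$ and $k^5|\bl|\le N^{1-\eps}$. Then
\[
\E\prod_{i=1}^p\chi_\pi(w_i)=\sum_{\gamma\text{ compatible with }\bw}W(\gamma,\bw),
\qquad |W(\gamma,\bw)|\le C\Big(\frac{Ck^{12}}N\Big)^{h}.
\]
If $\pi$ is the adjoint representation and all vertices of $G$ are simple and of degree at most three, then $W(\gamma,\bw)=N^{-h}\big(1+O(|\bl|/N)\big)$.
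\end{lemma}

\subsection{The quotient graph}

Projecting the identifications from $\tC$ to $\cC$ defines a quotient graph $Q$ of $\cC$, together with maps $G\to Q\to R$. The map $\cC\to Q$ is locally injective, and no side is identified with itself in reverse, because both properties hold for $\cC\to R$.

The {\it multiplicity} of an edge of $Q$ is the number of sides of $\cC$ over it. By (G1) it is at least two. An edge is {\it heavy} if its multiplicity is at least three. Let $\Sigma\subset Q$ be the union of the closed heavy edges and the images of the branch vertices of $G$. The following inequality is the source of the gain in higher degree.

\begin{lemma}\label{lem:arcs}
The set $Q\setminus\Sigma$ is a disjoint union of circles and of $L$ open arcs. Over it, $\cC$ is a two-fold cover and $G$ is a $k$-fold cover. Moreover,
\[
L\le 3h/\kappa .
\]
\end{lemma}

Define the mass of a gluing by
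\[
\mass(\gamma)=q^{-|\bl|/2}\,\#\{\bw:\bw\text{ is compatible with }\gamma\}.
\]
Heavy edges make the mass exponentially small, so only the arcs and circles of Lemma~\ref{lem:arcs} are free to be long. This leads to the next estimate.

\begin{lemma}\label{lem:count}
For all $\ell\ge1$ and $h\ge0$, the gluings with $|\bl|\le\ell$ and excess $h$ have total mass at most
\[
(2k)^{C(h+k)}\,\ell^{\,p}\;\bar h^{\,h}\,(\ell/\bar h)^{3h/\kappa}.
\]
\end{lemma}

\section{Asymptotics}\label{sec:asymp}

The three lemmas give a bound on the joint moments of the $Z_\ell$.

\begin{theorem}\label{thm:mom}
For every $p\ge1$ and $0<\eps<1/3$ there is $\delta>0$ with the following property. If $\pi$ has degree $1\le k\le N^\delta$ and $1\le\ell\le N^{\kappa/3-\eps}$, then
\[
\sum_{\ell_1+\cdots+\ell_p\le\ell}\big|\E\, Z_{\ell_1}\cdots Z_{\ell_p}\big|\le(2k)^{Ck}\ell^{\,p}.
\]
\end{theorem}

A polynomial of degree $\ell$ resolves the edge of the spectrum on the scale $\ell^{-2}$. This yields the main estimate of the paper.

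\begin{theorem}\label{thm:norm}
For every $\eps>0$ there is $\delta>0$ such that, with probability tending to one,
\[
\Big|\,\|H_\pi\|-2\sqrt q\,\Big|\le N^{-\frac23\min(k,3)+\eps}
\]
holds simultaneously for all irreducible representations $\pi$ of degree $1\le k\le N^\delta$. The probability that one of the upper bounds on $\|H_\pi\|$ fails is at most $\exp(-N^\delta)$.
\end{theorem}

\begin{remark}
For $k\le3$ the error is $n^{-2/3}$ up to a factor of order $N^\eps$, as for a Wigner matrix of the same dimension. For $k\ge4$ one expects the error to be of order $n^{-2/3}$ as well. We prove only $N^{-2+\eps}$.
\end{remark}

\begin{remark}\label{rem:limit}
The range of Theorem~\ref{thm:mom} cannot be extended beyond $\ell=O(N)$ in any fixed degree. With probability at least $e^{-KN}$, where $K=K(g,k)$, every $U_s$ moves the first and last $k$ basis vectors by less than a small constant. The highest weight vector is then almost invariant, and $\|H_\pi\|$ is close to $2g$. This event alone makes $\E Z_\ell$ exponentially large once $\ell$ is even and $\ell/N$ is large.
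\end{remark}

\section{Distribution of the Gap}\label{sec:gap}

All the representations in \eqref{eq:Lambda} other than the adjoint have degree at least four. By Theorem~\ref{thm:norm}, their norms are indistinguishable from $2\sqrt q$ on the scale $N^{-4/3}$ of the adjoint representation.

\begin{theorem}\label{thm:gap}
There is $\delta>0$ such that, for every sequence $t=t(N)$ with $2\le t\le N^\delta$,
\[
(AN^2)^{2/3}\Big(\frac{\Lambda_t}{\sqrt q}-2\Big)\Rightarrow\max(\xi_1,\xi_2,0),
\]
where $\xi_1$ and $\xi_2$ are independent with distribution function $F_1$.
\end{theorem}

The two parts of the limiting law correspond to two different behaviors of the sequence $\Lambda_1\le\Lambda_2\le\cdots$.

\begin{corollary}\label{cor:gap}
For every $0<\eps<2/3$ there is $\delta>0$ such that the following statements hold.
\begin{enumerate}
\item[(i)] With probability tending to $1-F_1(0)^2\approx0.31$, we have $\Lambda_t=\Lambda_1>2\sqrt q$ for all $t\le N^\delta$.
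\item[(ii)] With probability tending to $F_1(0)^2\approx0.69$, we have $\Lambda_1<2\sqrt q$, and $|\Lambda_t-2\sqrt q|\le N^{-2+\eps}$ for all $2\le t\le N^\delta$.
\end{enumerate}
\end{corollary}

\begin{remark}
With high probability, $\Lambda_t=\max(\Lambda_1,2\sqrt q)+O(N^{-2+\eps})$ for all $2\le t\le N^\delta$. So one eigenvalue problem of size $N^2$ determines, to this accuracy, the gaps of all the problems of size $N^{2t}$.
\end{remark}

\section{Conclusion}

We have located the spectral edge of a fixed number of Haar unitaries to within $N^{-2+\eps}$ in all irreducible representations of degree between $3$ and $N^\delta$. This gives the order and the limiting law of the gap of random tensor product expanders of every order up to a power of $N$.

Two questions remain. The first is the structure of the atom in Theorem~\ref{thm:gap}. Our results do not decide whether the exact inequality $\Lambda_t\le2\sqrt q$ has probability bounded away from zero when $t\ge2$. That would require the edge behavior on the scale $n^{-2/3}$ in degrees four and higher, and Remark~\ref{rem:limit} shows that moments without truncation cannot supply it. The second is whether the same rates hold for general polynomials in the $U_s$.

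\clearpage
\section*{Appendix}

\noindent{\large\bf Appendix I: Proofs}

\bigskip

We begin with two coefficient bounds. The Weingarten formula \citep{CS} states that, for $r\le N$,
\[
\E\prod_{i=1}^rU_{x_iy_i}\overline{U_{x_i'y_i'}}
=N^{-r}\sum_{\sigma,\tau\in S_r}\Wg_r(\sigma\tau^{-1})\prod_{i=1}^r\delta_{x_ix'_{\sigma(i)}}\delta_{y_iy'_{\tau(i)}},
\]
where $\Wg_r$ is a class function on $S_r$, equal to $N^r$ times the usual Weingarten function. Monomials with unequal numbers of entries of $U$ and $\overline U$ have mean zero. The orthogonality relation \citep{CM17} states that, for each $j\le r$,
\begin{equation}\label{eq:orth}
\Wg_r(\alpha)=-\frac1N\sum_{i\ne j}\Wg_r\big((i\,j)\alpha\big)+\mathbf 1\{\alpha(j)=j\}\Wg_{r-1}(\alpha'),
\end{equation}
where $\alpha'$ is $\alpha$ with the fixed point $j$ removed, and $\Wg_0=1$.

\begin{lemma}\label{lem:wg}
If $r\le N^{1-\eps}$, then $\Wg_r(\mathrm{id})=1+O(r^2/N^2)$, and $|\Wg_r(\alpha)|\le2(C/N)^{|\alpha|}$ for all $\alpha\in S_r$.
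\end{lemma}

\begin{proof}
Put $\theta=8\sum_{i\ge1}(2/i)^{1+\eps}$. Let $\omega(\alpha)$ be the product of $(\theta/N)^{d-1}d^{-1-\eps}$ over the cycles of $\alpha$, where $d$ is the length of the cycle. Let $K=\max_\alpha|\Wg_r(\alpha)|/\omega(\alpha)$.

For $\alpha\ne\mathrm{id}$, apply \eqref{eq:orth} with $j$ in a cycle of length $d\ge2$. The transpositions that split this cycle contribute at most
\[
\frac{K\omega(\alpha)}\theta\sum_{i=1}^{d-1}\Big(\frac d{i(d-i)}\Big)^{1+\eps}\le\frac{K\omega(\alpha)}4 .
\]
Those that join it to another cycle contribute at most $\theta r^{2+\eps}N^{-2}K\omega(\alpha)\le K\omega(\alpha)/4$, since $(1-\eps)(2+\eps)<2$. Hence $K=|\Wg_r(\mathrm{id})|$. For $\alpha=\mathrm{id}$, \eqref{eq:orth} now gives
\[
|\Wg_r(\mathrm{id})-\Wg_{r-1}(\mathrm{id})|\le\theta rN^{-2}|\Wg_r(\mathrm{id})|.
\]
Iterating from $\Wg_0=1$ proves the first claim. Then $K\le2$, which proves the second.
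\end{proof}

For $D\in S_k$, let $[D]$ be the corresponding permutation operator, partially transposed in the last $b$ factors. It acts on $V^{\otimes a}\otimes\overline V^{\otimes b}$ and is drawn as a diagram with $k$ oriented strings. For $N\ge k$ these operators are linearly independent.

\begin{lemma}\label{lem:proj}
For $N\ge k$ we have $P=\sum_{D\in S_k}c_D[D]$, with $c_{\mathrm{id}}=1$ and $|c_D|\le(k/N)^{|D|}$.
\end{lemma}

\begin{proof}
For $i\le a<j$, the operator $[(i\,j)]$ is a contraction followed by its adjoint. Thus $P$ is the projection onto the kernel of the positive semidefinite operator $\sum_{i\le a<j}[(i\,j)]$, and $I-P$ is a polynomial in this operator without constant term. The $[D]$ with $D\notin S_a\times S_b$ are the diagrams that contract some pair of inputs, and they span an ideal of the diagram algebra. Therefore $c_{\mathrm{id}}=1$, and $c_D=0$ for the other $D\in S_a\times S_b$.

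Suppose that $[D]$ contracts the inputs $i$ and $j$. The coefficient of $[D]$ in the identity $P[(i\,j)]=0$ is
\[
Nc_D+\sum_{D'}c_{D'}=0 .
\]
Here $D'$ runs over the $k-1$ diagrams obtained by exchanging the terminal points of that string and one other string. Each $D'$ differs from $D$ by a transposition. With $K=\max_D|c_D|(N/k)^{|D|}$, it follows that $|c_D|(N/k)^{|D|}\le(1-1/k)K$. So the maximum is attained at the identity, and $K=1$.
\end{proof}

\bigskip
\begin{proof}[Proof of Lemma~\ref{lem:exp}]
Expand each character by \eqref{eq:char}. The coefficients there have modulus at most one, and the choice of the $\alpha_i$ gives the cover $\tC$. Since $P$ is a projection that commutes with $\rho$ and with the $\alpha_i$, we may insert a copy of $P$ at every gap.

Write the traces in coordinates. Each slot of $\tC$ carries an entry of some $U_s$ or $\overline U_s$, and its two sides carry the row and the column index. With our orientation, entries of $U_s$ are traversed from row to column, and entries of $\overline U_s$ from column to row. Hence the tuples $(\sigma_s,\tau_s)_{s\le g}$ in the Weingarten formula are exactly the pairings compatible with $\bw$. Apart from the coefficients in \eqref{eq:char}, a pairing contributes
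\begin{equation}\label{eq:weight}
N^{-k|\bl|/2}\prod_{s=1}^g\Wg(\sigma_s\tau_s^{-1})\cdot\mathcal N,
\end{equation}
where $\mathcal N$ is obtained by contracting the copies of $P$ according to the pairing. If (G1) fails, a $V$ leg and a $\overline V$ leg on the same side of one copy of $P$ are contracted, and $\mathcal N=0$. So only gluings contribute.

Let $J=\sum_s|\sigma_s\tau_s^{-1}|$, and let $f$ be the number of vertices of $G$ formed by gaps. A cycle of length $d$ of $\sigma_s\tau_s^{-1}$ is a vertex of $G$ of degree $2d$ formed by midpoints. There are $k|\bl|/2-J$ such vertices, and $G$ has $k|\bl|$ edges. Hence
\begin{equation}\label{eq:euler}
f-k|\bl|/2-J=-h,\qquad J\le h .
\end{equation}

It remains to estimate $\mathcal N$. Let $\phi$ be the permutation of the corners over gaps whose cycles are the $f$ gap vertices. Expand every $P$ by Lemma~\ref{lem:proj}. A term is a permutation $D$ of these corners that preserves each gap. Its modulus is at most $(k/N)^{|D|}N^{\#(\phi D)}$, where $\#$ counts cycles. The term $D=\mathrm{id}$ equals $N^f$.

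Consider an orbit of the group $\langle\phi,D\rangle$ that contains $f'$ vertices. Euler's inequality for a transitive pair of permutations gives $\#(\phi D)-|D|\le2-f'$ on this orbit. The right side equals $f'$ if $f'=1$, and is at most zero otherwise. Call a vertex {\it touched} if $D$ moves one of its corners. A touched simple vertex lies in an orbit with $f'\ge2$. Consequently
\[
\#(\phi D)-|D|\le f-\#\{\text{touched simple vertices}\}.
\]
The permutation $D$ is specified by the set of touched vertices and by the images of their corners, with at most $k$ choices for each corner. Also $|D|$ is at most the number of these corners. It follows that
\begin{equation}\label{eq:N}
\big|N^{-f}\mathcal N-1\big|\le\prod_v\big(1+k^{2\deg v}\eta_v\big)-1,
\end{equation}
where $v$ runs over the gap vertices, $\eta_v=1/N$ if $v$ is simple, and $\eta_v=1$ otherwise.

Every vertex of degree two is simple. Otherwise, a side at one of its corners would be paired with a lift of the same side of $\cC$, contrary to (G1), or with a lift of the adjacent side, contrary to local injectivity. The vertices of degree two therefore contribute at most $(1+k^4/N)^{k|\bl|}\le e$ to the product in \eqref{eq:N}. The branch vertices contribute at most $(2k^2)^{6h}$. Together with \eqref{eq:weight}, \eqref{eq:euler} and Lemma~\ref{lem:wg}, this proves the bound on $W$.

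Under the assumptions of the last statement, \eqref{eq:char} has a single term, with coefficient one. Midpoint vertices have even degree, so $J=0$. The right side of \eqref{eq:N} is $O(|\bl|/N)$, and Lemma~\ref{lem:wg} finishes the proof.
\end{proof}

\bigskip
\begin{proof}[Proof of Lemma~\ref{lem:arcs}]
Let $y\in\cC$ lie over a vertex of $Q\setminus\Sigma$. Each of the two sides at $y$ is identified with exactly one other side. Every lift of $y$ is a corner of a vertex of degree two in $G$. The other corner of that vertex lies over a point $y'\ne y$ at which the two partner sides meet, and $y'$ does not depend on the lift. Thus $y$ is identified only with $y'$, and the vertex has degree two in $Q$. This proves the first two statements.

Let $\Sigma^+$ be the closed neighborhood of $\Sigma$ of radius one quarter of an edge. It has $2L$ boundary points, which we call {\it ends}. Its preimage in $\cC$ consists of whole cycles and of closed intervals, which we call {\it passages}. Each end has two preimages in $\cC$, and each of these is an endpoint of a passage. So the ends and the passages are the vertices and the edges of a 2-regular multigraph. We call its cycles {\it junctions}. Their lengths add up to $2L$.

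Let $G^+$ be the preimage of $\Sigma^+$ in $G$. Its leaves are the $2kL$ lifts of the ends. The leaves and the lifted passages form a $k$-fold cover of the multigraph above. The cycles of this cover, which we call {\it lifted junctions}, are the boundary components of the ribbon graph $G^+$ that contain a leaf. All branch vertices lie in $G^+$. Hence
\[
h=\sum_K\Big(\frac{d(K)}2-\chi(K)\Big),
\]
where $K$ runs over the components of $G^+$ and $d(K)$ is the number of leaves of $K$. A tree has one boundary component and at least two leaves. Any other component has $\chi(K)\le0$. Give a lifted junction of length $d$ the {\it charge} $d/2-1$ if it bounds a tree, and the charge $d/2$ otherwise. The charges are nonnegative and add up to at most $h$. The charge is at least $d/6$ unless the lifted junction bounds a tree with two leaves, that is, a path.

We claim that the lifts of a junction of length $d$ have total charge at least $\kappa d/6$. A path identifies two lifted passages along their whole length, so it can lie only over a junction of length one or two. Length one is impossible. In that case the passage would be identified with itself by a reflection, which either folds $\cC$ at a vertex or reverses a side. So if $d\ne2$, the total charge is at least $kd/6$.

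Now let $d=2$, and suppose that every lift bounds a path. All these paths identify the two passages by the same isometry, namely the one that matches endpoints over the same end. The paths use up all lifts of the two passages, so these passages are identified with nothing else. Their image in $Q$ then meets no heavy edge and has no branch vertex above it. This is impossible, because the image of every passage meets $\Sigma$. Hence some lift does not bound a path. Its length is even, so its charge is at least $1\ge\kappa d/6$. This proves the claim.

Summing over the junctions gives $h\ge\kappa L/3$.
\end{proof}

\bigskip
\begin{proof}[Proof of Lemma~\ref{lem:count}]
{\it Words.} Let $M$ be the number of sides of $\cC$ over heavy edges. Then $Q$ has at most $|\bl|-M/6$ edges. Consider the equivalence relation on slots generated by the identifications of their sides. In a compatible tuple, one letter determines all letters of its class. The two sides of a slot have different images in $R$, so each class accounts for at least two edges of $Q$. There are therefore at most $|\bl|/2-M/12$ classes. Reveal the letters in order. The first slot of a class admits at most $q$ letters, or $q+1$ at the start of a word. Hence
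\begin{equation}\label{eq:mass}
\mass(\gamma)\le2^pq^{-M/12}.
\end{equation}

{\it Lengths.} Add the images of the roots to $\Sigma$, and call the result $\Sigma'$. Every component of $Q$ meets $\Sigma'$, so $Q\setminus\Sigma'$ consists of $L'\le L+p$ open arcs. Erase the vertices inside these arcs, together with their preimages in $\cC$, $\tC$ and $G$. This turns $G$ into a marked ribbon graph $G^\circ$ with $e^\circ=k(M+2L')/2$ edges.

The graph $G^\circ$ determines its boundary. The labelled marks then determine the shortened cycles $\cC$, the cover, and hence the shortened quotient. The edges of multiplicity two in this quotient are exactly the $L'$ arcs. So $\gamma$ is determined by $G^\circ$ and the original lengths of the arcs. These are positive integers with sum at most $\ell$. With $y=\bar h/k\le\ell$, the number of choices for them is at most
\[
\binom\ell{L'}\le\frac{\ell^{L'}}{L'!}\le e^{y}(\ell/y)^{L'}.
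\]

Next erase all unmarked vertices of degree two in $G^\circ$, and call the result the {\it kernel}. It has $v\le2h+kp$ vertices and $E=v+h\le E_*:=3h+kp$ edges. The graph $G^\circ$ is determined by the kernel and by a positive length for each kernel edge, and these lengths add up to $e^\circ$. We have
\[
q^{-M/12}=q^{L'/6}q^{-e^\circ/(6k)},\qquad\sum_{j\ge1}q^{-j/(6k)}\le6k .
\]
Therefore, if a family of gluings has excess $h$, satisfies $|\bl|\le\ell$ and $L'\le L_*$, and gives rise to $\mathcal K$ different kernels, then its total mass is at most
\begin{equation}\label{eq:family}
2^p\,\mathcal K\,(6k)^{E_*}\,q^{L_*}\,e^{\bar h}\,(k\ell/\bar h)^{L_*}.
\end{equation}

{\it Kernels.} To construct a kernel with $v$ labelled vertices and $E$ edges, choose the degrees in at most $4^E$ ways, match the half-edges in at most $2^EE!$ ways, and place the marks in at most $(2E)^{kp}$ ways. Every component carries a mark, so a kernel has no nontrivial automorphism, and it is obtained at least $v!$ times. Since $E!/v!\le E^h$, summing over $E$ gives
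\begin{equation}\label{eq:kernels}
\mathcal K\le16^{E_*}(2E_*)^{kp}E_*^{\,h}\le(2k)^{C(h+k)}\bar h^{\,h}.
\end{equation}
In the last step we used $x^j\le j!\,e^x$ twice. By Lemma~\ref{lem:arcs} we may take $L_*=3h/\kappa+p$. Substituting into \eqref{eq:family} proves the lemma.
\end{proof}

\bigskip
\begin{proof}[Proof of Theorem~\ref{thm:mom}]
If $\delta\le\eps/10$, Lemma~\ref{lem:exp} applies with $\eps/2$ in place of $\eps$. Since $\kappa\le3$, we have $\bar h^{\,h}(\ell/\bar h)^{3h/\kappa}\le\ell^{3h/\kappa}$. By Lemmas~\ref{lem:exp} and~\ref{lem:count}, the sum in the theorem is at most
\[
(2k)^{Ck}\ell^{\,p}\sum_{h\ge0}\Big(\frac{(2k)^C\ell^{3/\kappa}}N\Big)^h .
\]
Here $\ell^{3/\kappa}/N\le N^{-\eps}$, so the ratio of the geometric series is at most $1/2$ when $\delta$ is small.
\end{proof}

\bigskip
\begin{proof}[Proof of Theorem~\ref{thm:norm}]
We may assume $\eps<1/2$. Put $\eps_0=\eps/10$ and $\eta=N^{-2\kappa/3+8\eps_0}$. Let $\ell$ be the largest even integer not exceeding $\frac12N^{\kappa/3-\eps_0}$, and let $m$ be the largest even integer not exceeding $\ell^2N^{-2\eps_0}$. It suffices to show that $1-\eta\le\|Y_\pi\|\le1+\eta$. We use Theorem~\ref{thm:mom} with $\eps_0$ and $p=1,2$, and take $\delta\le\eps_0$ small.

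{\it Upper bound.} The polynomial $T_\ell+1$ is even and nonnegative on $\mathbb R$. By \eqref{eq:ihara},
\[
\E\big[T_\ell(\|Y_\pi\|)+1\big]\le n+|\E Z_\ell|\le N^{3k}.
\]
For $x\ge1+\eta$ we have $T_\ell(x)\ge\frac12e^{\ell\sqrt\eta}$, and $\ell\sqrt\eta\ge cN^{3\eps_0}$. By Markov's inequality, the probability that $\|Y_\pi\|>1+\eta$ for some $\pi$ is at most
\[
\sum_{k\le N^\delta}2\cdot4^kN^{3k}\exp(-cN^{3\eps_0})\le\exp(-N^\delta).
\]

{\it Lower bound.} The weights $(q-1)q^{-i}$ in \eqref{eq:f} add up to at most one. Hence
\[
\nu_{m,\ell}\ge\beta_m(0)-\beta_m(2)\ge cm^{-3/2}.
\]
Suppose that $\|Y_\pi\|<1-\eta$. By Hoeffding's inequality,
\[
\Tr f_{m,\ell}(Y_\pi)\le n\big(e^{-m\eta}+2e^{-\ell^2/(2m)}\big)\le n\nu_{m,\ell}/2 .
\]
By \eqref{eq:f}, the sum $\sum_{j\le\ell}\beta_m(j)Z_j$ then has modulus at least
\[
cnm^{-3/2}\ge ck^{-k}N^{k-\kappa+6\eps_0}.
\]
By Theorem~\ref{thm:mom}, its second moment is at most $(2k)^{Ck}N^{2\eps_0}$. Chebyshev's inequality and a union bound show that the probability of this event for some $\pi$ is at most
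\[
N^{-10\eps_0}\sum_{k\le N^\delta}(2k)^{Ck}N^{-2(k-\kappa)}.
\]
For $k\ge4$ we have $k-\kappa\ge k/4$. So the sum is bounded when $\delta$ is small, and the probability tends to zero.
\end{proof}

\bigskip
\begin{proof}[Proof of Theorem~\ref{thm:gap} and Corollary~\ref{cor:gap}]
Fix $0<\eps<2/3$. By \eqref{eq:Lambda} and Theorem~\ref{thm:norm}, with probability tending to one we have, for all $2\le t\le N^\delta$,
\[
\Lambda_t=\max(\Lambda_1,\Lambda_t'),\qquad|\Lambda_t'-2\sqrt q|\le N^{-2+\eps}=o(N^{-4/3}),
\]
where $\Lambda_t'$ is the maximum over the constituents of degree at least four. Lemma~\ref{lem:adj} below shows that $(AN^2)^{2/3}(\Lambda_1/\sqrt q-2)\Rightarrow\max(\xi_1,\xi_2)$. This limit has a continuous distribution, and both results follow.
\end{proof}

\bigskip
\noindent{\large\bf Appendix II: The Adjoint Representation}

\bigskip

In this appendix $a=b=1$, $n=N^2-1$ and $Y=Y_\pi$. Let $n'=\lfloor An\rfloor$, and let $X$ be an $n'\times n'$ GOE matrix with $\E X_{ij}X_{rs}=(\delta_{ir}\delta_{js}+\delta_{is}\delta_{jr})/n'$. Constants may also depend on the numbers $\tau_i$ introduced below.

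\begin{lemma}\label{lem:adj}
For every real $z$, $\ \PP\big(2n'^{\,2/3}(\|Y\|-1)\le z\big)\to F_1(z)^2$.
\end{lemma}

\begin{proof}
Fix $\tau_1,\ldots,\tau_p>0$ and integers $m_i=2\tau_in'^{\,2/3}+O(1)$ of arbitrary parities. Put $\ell_0=\lfloor N^{2/3+1/200}\rfloor$. In the first four steps we show that the two quantities
\begin{equation}\label{eq:two}
\E\prod_{i=1}^p\sum_{j=1}^{\ell_0}\beta_{m_i}(j)Z_j
\qquad\text{and}\qquad
\E\prod_{i=1}^p\big(\Tr(X/2)^{m_i}-n'\nu^{\rm sc}_{m_i}\big)
\end{equation}
are bounded and differ by $o(1)$. Here $\nu_m^{\rm sc}=2\beta_m(0)/(m+2)$ is the $m$-th moment of the semicircle law on $[-1,1]$.

\medskip
{\it Step 1: regular junctions.} Call a junction {\it regular} if it has length three and has two lifts, both bounding trees. Each tree is a tripod, and the lengths of its legs are determined by the lengths of the three passages. So the two tripods induce the same identification of the passages, and there is no other. The corresponding component of $\Sigma$ is therefore a single trivalent vertex of $Q$, with two trivalent vertices of $G$ above it. We call these two vertices {\it twins}, and likewise their half-edges over a common half-edge of $Q$.

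The lifts of any other junction, of length $d$, have total charge at least $d/2$. Indeed, by the proof of Lemma~\ref{lem:arcs}, the total is at least $1$ for $d=1,2$, at least $2$ for $d=3$, and at least $d-2$ for $d\ge4$. A regular junction has total charge one. Let $u$ be the number of regular junctions, and put $h'=h-u$. The other junctions have total length at most $2h'$, and so
\begin{equation}\label{eq:Lprime}
L'\le(3h-h')/2+p .
\end{equation}
Call $\gamma$ {\it cubic} if $\Sigma$ consists only of the vertices of regular junctions. If $h'=0$ and $\gamma$ is not cubic, then some component of $\Sigma$ has no end. It is a whole component of $Q$, so it contains a root, and \eqref{eq:Lprime} improves by one.

\medskip
{\it Step 2: a sharper count.} For given $h$ and $h'$, the number of kernels satisfies
\begin{equation}\label{eq:kernels2}
\mathcal K\le C^{h+1}\,\bar h^{\,h/2+10h'}.
\end{equation}
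To see this, note that the kernel vertices other than twins have total degree at most $6h'+4p$. At most $2h'+2p$ ends of the arcs of $Q\setminus\Sigma'$ are not at regular junctions. An arc with both ends at regular junctions lifts to two kernel edges, which match one pair of twin half-edges with another. So all but at most $10h'+8p$ half-edges are matched in twin pairs.

Label the $u$ pairs of twin vertices. The remaining vertices, the exceptional half-edges with their matching, the marks, and the cyclic orders at the twins can be chosen in at most $C^{h+1}\bar h^{\,10h'}$ ways. The twin pairs of half-edges can be matched in at most $C^uu^{3u/2}$ ways. Division by $u!$ gives \eqref{eq:kernels2}.

Let $\ell=xN^{2/3}$ with $1\le x\le 2pN^{1/200}$. Expand $\sum_{|\bl|\le\ell}\E\prod_iZ_{\ell_i}$ by Lemma~\ref{lem:exp}. By \eqref{eq:family}, \eqref{eq:Lprime} and \eqref{eq:kernels2}, the terms with given $h$ and $h'$ have total modulus at most
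\begin{equation}\label{eq:hh}
C\ell^{\,p}\Big(\frac{Cx^{3/2}}{\bar h}\Big)^h\Big(\frac{\bar h^{11}}{\sqrt\ell}\Big)^{h'}.
\end{equation}
For non-cubic gluings with $h'=0$ there is a further factor $\bar h/\ell$. If $h\le N^{1/50}$, then $\bar h^{11}/\sqrt\ell\le N^{-1/10}$. If $h>N^{1/50}$, we use Lemma~\ref{lem:count} instead. It gives the bound $C\ell^{\,p}(Cx^{3/2}/\sqrt h)^h\le C\ell^{\,p}2^{-h}$. Altogether, the terms have total modulus at most $C\ell^{\,p}e^{Cx^{3/2}}$, and the non-cubic terms at most $CN^{-1/10}\ell^{\,p}e^{Cx^{3/2}}$.

In the first quantity in \eqref{eq:two}, group the terms by the integer $x=\lceil|\bl|/N^{2/3}\rceil$. Their weights satisfy
\begin{equation}\label{eq:gauss}
\prod_i\beta_{m_i}(\ell_i)\le CN^{-2p/3}e^{-cx^2}.
\end{equation}
Thus this quantity is bounded, and the non-cubic gluings contribute $o(1)$ to it. Moreover, its tails in $h$ and in $x$ are small uniformly in $N$.

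\medskip
{\it Step 3: cubic gluings.} A {\it map} $\Gamma$ is obtained from $p$ rooted polygons, with $\ell_1,\ldots,\ell_p$ edges, by gluing their edges in pairs, each pair in either direction. Let $s(\Gamma)$ be its number of edges minus its number of vertices. Call $\Gamma$ {\it reduced} if it has no vertex of degree one, and {\it cubic} if all its degrees are two or three.

In a cubic gluing, no midpoint lies over $\Sigma$. So the slots of $\cC$ are identified in pairs, and we get a cubic map. Conversely, a cubic map that admits compatible words comes from exactly one gluing, by (G1). The graph $G$ of this gluing is the orientation double cover of $\Gamma$. Its vertices are simple and $h=2s$. By Lemma~\ref{lem:exp}, $W=n^{-s}(1+o(1))$ for fixed $s$.

The compatible tuples are the labellings of the directed edges of $\Gamma$ by letters, with inverse letters on opposite edges, such that the letters leaving each vertex are distinct. There are $(q+1)q(q-1)$ choices at each of the $2s$ trivalent vertices. As $j\to\infty$, there are $(1+o(1))q^{j-1}/(q+1)$ reduced words of length $j$ with given first and last letters, and $(1+o(1))q^j$ cyclically reduced words of length $j$. Suppose that the $3s$ segments between trivalent vertices, and all circular components, have at least $\log N$ edges. Then
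\[
\mass(\gamma)=(1+o(1))\,\frac{[(q+1)q(q-1)]^{2s}}{[q(q+1)]^{3s}}=(1+o(1))A^{-s}.
\]
For fixed $s$, only $O(\ell^{3s+p-1}\log N)$ cubic maps with $|\bl|\le\ell$ have a shorter segment or circle. They are negligible by \eqref{eq:mass}. Hence, for fixed $s$ and $x$, the cubic gluings contribute
\begin{equation}\label{eq:maps}
\sum_\Gamma n'^{\,-s(\Gamma)}\prod_{i=1}^p\beta_{m_i}(\ell_i)
\end{equation}
up to $o(1)$, where $\Gamma$ runs over the cubic maps with these values of $s$ and $x$.

\medskip
{\it Step 4: the GOE.} By Wick's formula, $\E\prod_i\Tr X^{m_i}$ is the sum of $n'^{\,-s(\Gamma)}$ over all maps whose polygons have $m_1,\ldots,m_p$ edges. Subtracting the semicircle moments removes the maps with a tree component. Deleting leaves repeatedly then gives a reduced map. The deleted edges of the $i$-th polygon form a circular non-crossing partial pairing that encloses none of the $\ell_i\ge1$ remaining edges. There are $\binom{m_i}{(m_i-\ell_i)/2}=2^{m_i}\beta_{m_i}(\ell_i)$ such pairings. So the second quantity in \eqref{eq:two} is exactly \eqref{eq:maps}, summed over all reduced maps.

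The kernel of a reduced map, with the $p$ roots as marks, has at most $3s+p$ edges, and it has fewer if the map is not cubic. As in \eqref{eq:kernels}, with a factor two for the twist of each edge and the direction of each root, there are at most $C^{s+1}\bar s^{\,s}$ kernels. Hence, for every $x\geq1$, the sum of $n'^{\,-s}$ over the reduced maps with given $s$ and with $|\bl|\le\ell=xN^{2/3}$ is at most $C\ell^{\,p}(Cx^3/\bar s^2)^s$. For fixed $s$ and $x$, the non-cubic maps contribute $O(\ell^{\,p-1})$ to this sum. By \eqref{eq:gauss}, the tails in $s$ and $x$ are again uniformly small. This proves the claim about \eqref{eq:two}.

\medskip
{\it Step 5: from moments to the edge.} For even $m$, dominated convergence in \eqref{eq:f} gives
\[
\nu_{m,\ell_0}\sim\frac{2\beta_m(0)}m\sum_{i\ge1}(q-1)i^2q^{-i}\sim A\,\nu^{\rm sc}_m .
\]
For odd $m$ both sides vanish. So $n\nu_{m_i,\ell_0}=n'\nu^{\rm sc}_{m_i}+o(1)$, and these numbers are bounded.

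Let $\Omega=\{\|Y\|\le1+N^{-4/3+1/400}\}$ and $\widetilde Y=Y\mathbf 1_\Omega$. By Theorem~\ref{thm:norm}, $\PP(\Omega)\to1$. On $\Omega$, every eigenvalue $y$ satisfies $|T_j(y)|\le\exp(2jN^{-2/3+1/800})$, and therefore $|y^{m_i}-f_{m_i,\ell_0}(y)|\le e^{-N^c}$. All moments of $\Tr f_{m_i,\ell_0}(Y)$ are bounded by Step~2, so the Cauchy--Schwarz inequality disposes of $\Omega^c$. We conclude that
\begin{equation}\label{eq:match}
\E\prod_i\Tr\widetilde Y^{m_i}=\E\prod_i\Tr(X/2)^{m_i}+o(1).
\end{equation}

For even $m=2\tau n'^{\,2/3}+O(1)$, put $S^\pm(\tau)=\frac12\Tr(\widetilde Y^m\pm\widetilde Y^{m+1})$. Let $\zeta_j^\pm=2n'^{\,2/3}(\pm y_j-1)$, where the $y_j$ are the eigenvalues of $\widetilde Y$. Separating the terms with $|\zeta_j^\pm|\le N^{1/100}$ shows that $S^\pm(\tau)-\sum_je^{\tau\zeta_j^\pm}$ tends to zero in every $L^r$.

The joint moments of the $S^+$ and the $S^-$ factorize in the limit. Indeed, they are computed from \eqref{eq:maps} with the weight $(\pm1)^{\ell_i}\frac12(\beta_{m_i}+\beta_{m_i+1})(\ell_i)$ for the $i$-th polygon. By the local limit theorem, this weight is $(\pm1)^{\ell_i}(2\pi m_i)^{-1/2}(e^{-\ell_i^2/(2m_i)}+o(1))$. If a component of a map contains polygons of both signs, then some kernel edge borders one polygon of each sign. The sum over the length of this edge is an alternating Riemann sum, so such kernels contribute $o(1)$. The sum over the remaining maps is a product.

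We finish with the argument of \citet{Sos}, using two known facts on the GOE \citep{TW,Sos}. The mixed moments of $S^+(\tau_1),\ldots,S^+(\tau_p)$, formed with $X/2$, converge to the Laplace transforms of the moment measures of the Airy$_1$ point process. The number of points of that process in $(z,\infty)$ is determined by its moments, and it vanishes with probability $F_1(z)$. The first fact holds for $S^-$ as well, by symmetry.

By \eqref{eq:match} and the factorization, the Laplace transforms of the joint moment measures of $(\zeta^+,\zeta^-)$ converge on the positive orthant to those of two independent Airy$_1$ processes. By the continuity theorem, the joint moments of $\#\{j:\zeta^+_j>z\}$ and $\#\{j:\zeta^-_j>z\}$ converge too, and hence so does their joint law. The probability that both counts vanish tends to $F_1(z)^2$, which proves the lemma.
\end{proof}

\end{document}
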